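\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\epsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Sharp enhanced dissipation near the dipole]{Sharp enhanced dissipation and streamline averaging near the dipole on the square torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the two dimensional Navier--Stokes equations with small viscosity $\nu$, linearized at the dipole with stream function $e^{-\nu t}(\cos x+\cos y)$. We prove that, modulo the lowest Fourier modes, every $L^2$ vorticity perturbation relaxes on the time scale $\nu^{-1/2}$ to the solution of a streamline averaged equation, up to an error that vanishes with $\nu$. In the symmetry classes without slow modes the decay is exponential. The time scale is optimal. This settles at the linear level the metastability problem for the symmetric dipole, which has remained open since the work of Beck and Wayne on bar states. The proof rests on a resolvent inequality that is uniform in the viscosity, in which the nonlocal term is treated by compactness. The main difficulties come from the separatrix, the vortex centers, and singular zero modes of the inviscid problem. We also obtain the sharp averaging time for a passive scalar in the cellular flow.
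\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

Freely decaying two dimensional flows on the torus $\T^2=(\R/2\pi\Z)^2$ organize themselves into large coherent structures long before the viscous time $\nu^{-1}$. Two kinds are seen in simulations \cite{YMC}. The \emph{bar states} are shear flows with stream function $\cos y$. The \emph{dipoles} are pairs of opposite vortices with stream function $\cos x+\cos y$. On the square torus the dipole is the more common outcome.

Beck and Wayne \cite{BW} proposed to explain this metastability by enhanced dissipation in the linearized equation. For bar states they proved decay at the rate $e^{-c\nu^{1/2}t}$ after dropping the nonlocal term, and they left the dipoles aside as the harder case. Lin and Xu \cite{LX}, adapting the RAGE argument of \cite{CKRZ}, obtained enhanced damping without a rate for the full equation near bar states. For dipoles they proved a RAGE theorem for the inviscid flow, and pointed out that enhanced damping is much more delicate there. The rate $\nu^{1/2}$ for bar states was then established in \cite{IMM,WZZ,WZ}.

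Sharp rates are now also known for the Oseen vortex \cite{LWZ} and for large classes of shear flows, see for example \cite{Jia,BCJ}. In all these cases a continuous symmetry reduces the resolvent equation to ordinary differential equations. The dipole has no such symmetry, and it has both elliptic and hyperbolic stagnation points. Very recently Dahne and Jia \cite{DJ} proved inviscid damping and vorticity depletion for the linearized \emph{Euler} equation at the dipole. For positive viscosity we are not aware of any quantitative enhancement of the decay.

Even the passive scalar problem is only partly understood for this flow, which is the standard cellular flow in rotated coordinates. Bru\`e, Coti Zelati and Marconi \cite{BCM} showed that the rate is at most of order $\nu^{1/2}$ and gave a lower bound of smaller order. Vukadinovic \cite{Vu} obtained the rate $\nu^{1/2}$ for a model with averaged diffusion, and compared it with the true solution for smooth data restricted near the hyperbolic points. A basic obstacle is that the streamline average does not commute with the Laplacian. Dolce, Johansson and Sorella \cite{DJS} therefore formulated the goal as exponential relaxation up to a small correction, and reached it for flows close to radial ones.

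In this paper we prove relaxation at the sharp rate $\nu^{1/2}$ for the full linearized Navier--Stokes equations at the dipole, for arbitrary $L^2$ data.

\subsection{Main equations}
Let
\begin{equation}
H=\cos x+\cos y,\qquad u=\nabla^\perp H=(\sin y,-\sin x),\qquad D=u\cdot\nabla .
\end{equation}
The field $e^{-\nu t}u$ solves the unforced Navier--Stokes equations. The linearized equation for a mean zero vorticity perturbation is
\begin{equation}\label{LNS}
\partial_t\omega+e^{-\nu t}D(1+\Delta^{-1})\omega=\nu\Delta\omega,\qquad \omega(0)=\omega_0 .
\end{equation}
As in \cite{BW,WZZ}, we work on $0\le t\le\nu^{-1}$, the life span of the background flow.

Let $E={\rm span}\{\cos x,\cos y,\sin x,\sin y\}$. For $p\in E$ the function $e^{-\nu t}p$ solves \eqref{LNS}, so $E$ has to be factored out, as in \cite{LX}. Let $X$ be the orthogonal complement of $E$ and the constants in $L^2(\T^2)$, and let $\Pi$ be the orthogonal projection onto $X$. On $X$ we define
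\begin{equation}
K=(-\Delta-1)^{-1},\qquad M=1+K=(1+\Delta^{-1})^{-1},\qquad [f,g]=\la Mf,g\ra .
\end{equation}
Since $1\le M\le 2$, the norm $\|g\|_M=[g,g]^{1/2}$ is equivalent to the $L^2$ norm $\|g\|$. Our main unknown is
\begin{equation}\label{defg}
g=e^{\nu t}(1+\Delta^{-1})\omega\in X,\qquad\text{so that}\quad \Pi\omega=e^{-\nu t}Mg .
\end{equation}
Using $(\Delta+1)M=\Delta$, we get from \eqref{LNS} that
\begin{equation}\label{eqg}
M\partial_tg+e^{-\nu t}\Pi Dg=\nu\Delta g,\qquad g(0)=g_0 .
\end{equation}

Let $P_0$ be the streamline average, that is, the orthogonal projection onto functions of $H$, and let $P_\perp=1-P_0$. These projections commute with $\Pi$, see section \ref{sec:pre}. The slow dynamics takes place in $N=P_0X$. Let $\cP:X\to N$ be the projection that is orthogonal for $[\cdot,\cdot]$. Let $\cA$ be the positive self-adjoint operator on $(N,[\cdot,\cdot])$ with form domain $N\cap H^1$ defined by
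\begin{equation}\label{defA}
[\cA z,v]=\la\nabla z,\nabla v\ra\qquad\text{for all } v\in N\cap H^1 .
\end{equation}
It has compact resolvent. The function $\overline g(t)=e^{-\nu t\cA}\cP g_0$ is constant on streamlines and solves the \emph{averaged equation}
\begin{equation}\label{avg}
P_0M\partial_t\overline g=\nu P_0\Delta\overline g,\qquad P_0M\overline g(0)=P_0Mg_0 .
\end{equation}
This is a nonlocal version of the Freidlin--Wentzell equation \cite{FW}.

\subsection{Main results}
Let $R(x,y)=(-y,x)$. This rotation is a symmetry of the dipole.

\begin{theorem}\label{main}
There are constants $\nu_0,c_0\in(0,1)$ and $C_0>1$ with the following properties. Let $\nu\in(0,\nu_0)$, let $\omega_0\in L^2(\T^2)$ have mean zero, and define $\omega,g,\overline g$ by \eqref{LNS}, \eqref{defg} and \eqref{avg}.

(i) We have
\begin{equation}\label{m1}
\nu^{1/2}\int_0^{1/\nu}\|P_\perp g(t)\|^2\,dt\le C_0\|g_0\|^2 .
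\end{equation}

(ii) For $0\le t\le\nu^{-1}$,
\begin{equation}\label{m2}
\|g(t)-\overline g(t)\|\le C_0\Big(e^{-c_0\nu^{1/2}t}+\nu^{1/4}|\log\nu|^2\Big)\|g_0\| .
\end{equation}

(iii) If $\sum_{j=0}^3\omega_0\circ R^j=0$, in particular if $\omega_0$ is odd, then for $0\le t\le\nu^{-1}$,
\begin{equation}\label{m3}
\|\Pi\omega(t)\|\le C_0e^{-c_0\nu^{1/2}t}\|\Pi\omega_0\| .
\end{equation}

(iv) The rate $\nu^{1/2}$ is optimal in (i)--(iii). For each $\nu\in(0,\nu_0)$ there are data as in (iii), with $g_0\neq0$, such that $P_0g\equiv\overline g\equiv0$ and $\|g(t)\|\ge\frac12\|g_0\|$ for $0\le t\le c_0\nu^{-1/2}$.
\end{theorem}

By (iii), the second term in \eqref{m2} concerns only the $R$-invariant part of the solution. Some term of this kind is to be expected, because $\Delta$ does not preserve $N$. We do not claim that its size is optimal.

\begin{remark}
The theorem also determines the component of $\omega$ in $E$. Indeed,
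$\partial_t\big(e^{\nu t}(1-\Pi)\omega\big)=-e^{-\nu t}(1-\Pi)Dg$. The $R$-invariant part of $g$ does not contribute to the right hand side, and the rest decays by (iii). Hence there is $p_\infty\in E$ with
$$\|e^{\nu t}(1-\Pi)\omega(t)-p_\infty\|\lesssim\nu^{-1/2}e^{-c_0\nu^{1/2}t}\|g_0\|,\qquad 0\le t\le\nu^{-1}.$$
\end{remark}

Theorem \ref{main} is proved in section \ref{sec:proof}. Most of the work goes into the following inequality, which we shall use with $\e=\nu^{1/4}$. For $\e\in(0,1]$ set $\|v\|_\pm=\|(1-\e^2\Delta)^{\pm1/2}v\|$. Let $T\ge2\pi$ be the period of the streamline through a given point. It diverges logarithmically at the separatrix $\{H=0\}$.

\begin{proposition}\label{LAP}
For all $\e\in(0,1]$, $\lambda\in\R$ and $g\in X\cap H^1$ we have, with an absolute implied constant,
\begin{equation}\label{LAP0}
\|TP_\perp g\|\lesssim\e\|\nabla g\|+\e^{-2}\|\Pi Dg-i\lambda Mg\|_- .
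\end{equation}
\end{proposition}

The proof uses one nonclassical result from the literature. This is the fact that the inviscid operator has no nonzero eigenvalues, which we deduce from the damping theorem of \cite{DJ} in Lemma \ref{spec}. For a passive scalar no such input is needed.

\begin{theorem}\label{passive}
Let $\theta$ be a mean zero $L^2$ solution of $\partial_t\theta+D\theta=\nu\Delta\theta$ on $\T^2$. Let $\overline\theta$ be the function of $(t,H)$ that solves $\partial_t\overline\theta=\nu P_0\Delta\overline\theta$, $\overline\theta(0)=P_0\theta(0)$. For small $\nu$, the bounds \eqref{m1} and \eqref{m2} hold for $\theta,\overline\theta$ on the whole interval $0\le t<\infty$.

The bound \eqref{m1} also holds on each finite cover of $\T^2$, with $P_0$ the average over connected streamlines. In particular it holds for the four cell flow $\nabla^\perp(\sin x_1\sin x_2)$.
\end{theorem}

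\subsection{Main ideas and further problems}
\subsubsection{Main ideas of proof}
We follow the strategy that Jia \cite{Jia} used for monotonic shear flows. One first estimates the local part of the operator, uniformly in the viscosity. The nonlocal term is then a compact error. It is removed by a contradiction argument, whose limiting object would be an eigenfunction of the inviscid operator. A related contradiction argument for the Kolmogorov flow appears in \cite{IMM}.

For the dipole we have no usable fundamental solution, and we encode the viscosity in the norms of \eqref{LAP0} instead. Three new difficulties arise.

First, each frequency $\lambda\ne0$ resonates with infinitely many streamlines, which accumulate at the separatrix. In section \ref{sec:out} we treat all of them at once with the return map to a transversal curve.

Second, the nonlocal term is not compact at the vortex centers, where it scales like the main term. This is the mechanism of vorticity depletion \cite{BCV,DJ}. In section \ref{sec:in} we keep this part of the nonlocal term in the main operator. For angular modes $|k|\ge2$ we use a positive commutator, in the spirit of \cite{GNRS}. For $|k|=1$ we use a scale invariant form of the wave operator of Li, Wei and Zhang \cite{LWZ}.

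Third, the spectral condition fails at $\lambda=0$, even after removing $E$ and $N$. There are three further zero modes, identified in \cite{DJ}, which are singular on the separatrix. In section \ref{sec:lap} we show that they cannot occur as limits. The test functions live in a layer of width $\nu^{1/2}$, the scale familiar from the effective diffusivity of cellular flows \cite{Ch,FP}.

To pass to estimates in time we use a cutoff and Plancherel's theorem, as in \cite{BZ,HS,Wei,Jia}. This gives \eqref{m1}. The bound \eqref{m2} requires in addition a duality argument, which shows that slow and fast modes are only weakly coupled.

\subsubsection{Further problems}
Our results are linear. A nonlinear theory would have to follow the drift of the component in $E$, which leads to the asymmetric dipoles $a\cos x+b\cos y$. These have noncircular centers and open streamlines, and we do not treat them. It would also be interesting to prove the damping rates of \cite{DJ} uniformly in $\nu$.

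\subsection{Notations and conventions}
Functions are complex valued, and $\la\cdot,\cdot\ra$ is the $L^2$ inner product. We write $A\lesssim B$ if $A\le CB$ with $C$ independent of $\nu,\e,\lambda$ and of the functions involved, and $A\approx B$ if also $B\lesssim A$. Subscripts indicate further dependence. We set
$$\la\lambda\ra=(1+\lambda^2)^{1/2},\qquad \mu=|\lambda|/\la\lambda\ra,\qquad \Lambda=1+|\log\e| .$$
Whenever $g$ solves an equation with an error term called $f$, we write
\begin{equation}\label{defE}
\cE=\e\|\nabla g\|+\e^{-2}\|f\|_- .
\end{equation}
The norms $\|\cdot\|_\pm$ are dual to each other, and $\|v\|_+^2=\|v\|^2+\e^2\|\nabla v\|^2$. We use them on $\R^2$ as well.

\section{Preliminaries}\label{sec:pre}

\subsection{Geometry of the flow}
The set $\{H\ne0\}$ consists of two square cells, centered at $(0,0)$ and $(\pi,\pi)$. The flow turns clockwise in the first and counterclockwise in the second. The isometry $(x,y)\mapsto(y+\pi,x+\pi)$ exchanges the cells and commutes with $D$. Local estimates therefore need only be proved in the cell $\{H>0\}$.

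For $0<|h|<2$ the level set $\{H=h\}$ is a single closed orbit. With $a=(x+y)/2$ and $b=(x-y)/2$ we have $H=2\cos a\cos b$ and $(Da)^2=\cos^2a-H^2/4$. The period is therefore the complete elliptic integral
$$T(h)=4\int_0^{\pi/2}(1-m\sin^2\vartheta)^{-1/2}\,d\vartheta,\qquad m=1-h^2/4 .$$
It is analytic in $m$ near $m=0$, with $T=2\pi(1+m/4+O(m^2))$. Moreover $T'<0$ on $(0,2]$, and
\begin{equation}\label{period}
T(h)=4\log(8/|h|)+o(1),\qquad hT'(h)\to-4\qquad\text{as }h\to0 .
\end{equation}
If $s$ denotes time along an orbit, then $dx\,dy=ds\,dh$ and $P_0v=T^{-1}\oint v\,ds$. The function $T=T(H)$ belongs to every $L^p$, $p<\infty$. Multiplication by a function of $H$ commutes with $P_0$.

The rotation $R$ commutes with $D$ and $\Delta$, and preserves each orbit. Hence $P_0(v\circ R)=P_0v$. It follows that $P_0$ annihilates $\sin x$, $\sin y$ and $\cos x-\cos y$. It fixes $1$ and $H$, so it commutes with $\Pi$. The same symmetry, together with $P_0D=0$, shows that
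\begin{equation}\label{inv}
Dv\in X\qquad\text{if }v\in H^1\text{ and }v\circ R=v .
\end{equation}

Finally, since $\Delta H=-H$, the divergence theorem gives
\begin{equation}\label{kappa}
\kappa(h):=\oint_{H=h}|\nabla H|^2\,ds=\int_{|h|}^2h'T(h')\,dh'\approx2-|h|,\qquad \kappa'(h)=-hT(h).
\end{equation}

\subsection{Smoothing}
Let $J=e^{\e^4\Delta}$. This operator smooths at the scale $\e^2$ and commutes with $\Pi$ and $M$.

\begin{lemma}\label{smooth}
For $\e\in(0,1]$, $f\in H^{-1}$ and mean zero $v\in H^1$,
\begin{equation}\label{J1}
\|Jf\|\lesssim\e^{-1}\|f\|_-,\qquad \|v-Jv\|+\|DJv-JDv\|\lesssim\e^2\|\nabla v\|,
\end{equation}
and
\begin{equation}\label{J2}
\|T(v-Jv)\|\lesssim\e\|\nabla v\|,\qquad \|Tv\|_{L^2(|H|\le\e^{4j+1})}\lesssim\e^j\|\nabla v\|\quad(j=1,2).
\end{equation}
\end{lemma}

\begin{proof}
The bounds on $Jf$ and $v-Jv$ are immediate on the Fourier side. If $j_\e$ is the heat kernel on $\R^2$ at time $\e^4$, then
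$$(DJv-JDv)(z)=\int j_\e(z')\big(u(z)-u(z-z')\big)\cdot\nabla v(z-z')\,dz',$$
and $\int j_\e|z'|\,dz'\lesssim\e^2$. This proves \eqref{J1}.

For \eqref{J2} we use H\"older's inequality. Ladyzhenskaya's inequality gives $\|v-Jv\|_{L^4}\lesssim\e\|\nabla v\|$ and $\|v\|_{L^4}\lesssim\|\nabla v\|$. By \eqref{period}, $\int_{|H|\le\e^{4j+1}}T^4\lesssim\e^{4j+1}\Lambda^5\lesssim\e^{4j}$.
\end{proof}

\subsection{Absence of nonzero eigenvalues}
Let $(x_c,y_c)$ be the Cartesian coordinates measured from the center of the cell that contains $(x,y)$. Following \cite{DJ}, consider the zero modes and adjoint zero modes
\begin{equation}\label{six}
\sin x,\quad\sin y,\quad\cos x-\cos y,\quad x_c,\quad y_c,\quad\log|\cos b/\cos a| .
\end{equation}
We need only the following qualitative consequence of the inviscid damping estimates in that paper.

\begin{theorem}[Dahne--Jia \cite{DJ}]\label{DJ}
Let $\omega_0\in C^\infty(\T^2)$ satisfy $P_0\omega_0=0$ and be orthogonal to the six functions \eqref{six}. Let $\omega$ solve $\partial_t\omega+D(1+\Delta^{-1})\omega=0$ with $\omega(0)=\omega_0$. Then $\Pi\Delta^{-1}\omega(t)\to0$ in the sense of distributions as $t\to\infty$.
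\end{theorem}

\begin{lemma}\label{spec}
If $\lambda\in\R\setminus\{0\}$, $g\in X$, and $\Pi Dg=i\lambda Mg$ in the sense of distributions, then $g=0$.
\end{lemma}

\begin{proof}
Let $\omega$ be as in Theorem \ref{DJ} and $G=(1+\Delta^{-1})\omega$. Then $M\partial_tG=-\Pi DG$, so $\|G\|_M$ is constant, and $G(t)\to0$ weakly in $L^2$. We also have $\frac{d}{dt}[G,g]=\la G,i\lambda Mg\ra$, so $|[G,g]|$ is constant. Hence $\la\omega_0,g\ra=[G(0),g]=0$.

Apply this to $\omega_0=D\xi$ with $\xi\in C^\infty$. The functional $\xi\mapsto\la D\xi,g\ra$ vanishes whenever the six functionals $\la D\xi,w\ra$ do, with $w$ from \eqref{six}. Thus $Dg$ is a linear combination of the six distributions $Dw$. These are
$$\cos x\sin y,\quad-\sin x\cos y,\quad-2\sin x\sin y,\quad\sin y,\quad-\sin x,\quad\cos x-\cos y .$$
There are no terms supported on the separatrix, as one sees by multiplying $w$ by cutoffs that depend only on $H$. It follows that $i\lambda Mg=\Pi Dg$ contains only the frequencies $(\pm1,\pm1)$, and so does $g$. But $D$ changes the parity of the sum of the two frequencies, so $Dg$ contains none of these. Hence $g=0$.
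\end{proof}

\section{Bounds away from the vortex centers}\label{sec:out}

In this section we estimate the transport operator up to the separatrix. The source $q$ will later be the nonlocal term. What matters is that it enters through a norm that is compact relative to $H^2$.

\begin{proposition}\label{outer}
Fix $h_1\in(0,2)$. Let $\e\in(0,1]$, $\lambda\in\R$, $q\in W^{1,4}$, and let $g\in H^1$ be a mean zero solution of
\begin{equation}\label{tr}
(D-i\lambda)g=q+f .
\end{equation}
Then
\begin{equation}\label{out0}
\|TP_\perp g\|_{L^2(|H|<h_1)}\lesssim_{h_1}\cE+\la\lambda\ra^{-1}\|q\|_{W^{1,4}} .
\end{equation}
\end{proposition}

\begin{proof}
All constants may depend on $h_1$.

\emph{Step 1: Reductions.} Replace $g,q,f$ by $Jg$, $Jq$, $Jf+DJg-JDg$, keeping the original value of $\cE$. By Lemma \ref{smooth} it suffices to treat smooth functions satisfying \eqref{tr} and
\begin{equation}\label{out1}
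\e\|\nabla g\|+\e^{-1}\|f\|\lesssim\cE ,
\end{equation}
and to estimate the left hand side of \eqref{out0} on $\{\e^5<H<h_1\}$.

Let $c_1=\min\{1,(T(h_1)-2\pi)/4\}$, and define $h_2\in(h_1,2)$ by $T(h_2)=T(h_1)-2c_1$. We label the orbits $0<h\le h_2$ by their period $\tau=T(h)$. By \eqref{period},
\begin{equation}\label{out2}
h\approx|dh/d\tau|\approx e^{-\tau/4}.
\end{equation}

\emph{Step 2: The return map.} Let $\Phi_s$ be the flow of $u$, and let $\sigma_0(h)$ be the point $x=y=\arccos(h/2)$. The map $(s,h)\mapsto\Phi_s\sigma_0(h)$ is smooth, injective and area preserving on $[0,1]\times[0,h_2]$, and it avoids the zeros of $u$. By Fubini's theorem there is $s_0\in[0,1]$ such that the functions $\gamma(s,h)=\Phi_{s+s_0}\sigma_0(h)$ and $G(h)=g(\gamma(0,h))$ satisfy
\begin{equation}\label{out3}
\int_0^{h_2}|\partial_hG|^2\,dh\lesssim\|\nabla g\|^2 .
\end{equation}

Since $H(\gamma)=h$, we can write $\partial_h\gamma=\alpha u+n$ with $n=\nabla H/|\nabla H|^2$. The variational equation gives $(\partial_s\alpha)u=n\cdot\nabla u-u\cdot\nabla n$, so $|\partial_s\alpha|\lesssim|u|^{-2}$. On $\{0\le H\le h_2\}$ we have $|u|^2\gtrsim H$, because the only zeros of $u$ there are nondegenerate saddles with $H=0$. Thus $|\partial_h\gamma|\lesssim\tau/h$, that is,
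\begin{equation}\label{out4}
|\partial_\tau\gamma|\lesssim\tau\qquad\text{for }0\le s\le\tau .
\end{equation}

Define
$$Q(s,\tau)=\int_0^se^{-i\lambda s'}q(\gamma(s',h))\,ds',\qquad F(s,\tau)=\int_0^se^{-i\lambda s'}f(\gamma(s',h))\,ds',$$
and put $Q_*(\tau)=Q(\tau,\tau)$, $F_*(\tau)=F(\tau,\tau)$. Integrating \eqref{tr} along the orbit gives
\begin{equation}\label{out5}
g(\gamma)=e^{i\lambda s}(G+Q+F),\qquad m_\lambda G=Q_*+F_*,\qquad m_\lambda(\tau):=e^{-i\lambda\tau}-1 .
\end{equation}
Set $B_q(\tau)=\|q\|_{L^\infty}+(\oint|\nabla q|^2ds)^{1/2}$ and $B_f(\tau)=(\oint|f|^2ds)^{1/2}$. For $0\le s\le\tau$,
\begin{equation}\label{out6}
|Q|\lesssim\la\lambda\ra^{-1}\tau B_q,\qquad|\partial_\tau Q_*|\lesssim\tau^2B_q,\qquad|F|\le\tau^{1/2}B_f .
\end{equation}
For the first bound we integrate by parts when $|\lambda|\ge1$. The second follows from \eqref{out4}. Since $|e^{i\lambda s}-1|\lesssim\mu\tau$, we also have
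\begin{equation}\label{out7}
\oint|TP_\perp g|^2ds\le\tau^2\oint|g-G|^2ds\lesssim\tau^5\big(\mu^2|G|^2+\la\lambda\ra^{-2}B_q^2+B_f^2\big).
\end{equation}
It remains to bound $\mu G$. For this we may assume $\lambda\neq0$.

\emph{Step 3: Resonant orbits.} Let $\ell=c_1/\la\lambda\ra$. Around each zero $\tau_0$ of $m_\lambda$ take the interval $I=[\tau_0-\ell,\tau_0+\ell]$. These intervals are disjoint. Outside their union $|m_\lambda|\gtrsim\mu$, so
\begin{equation}\label{out8}
\mu|G|\lesssim|Q_*|+|F_*| .
\end{equation}

Now let $I$ meet the range $\e^5<h<h_1$. Then $h\le h_2$ on $I$ and $\tau_0\lesssim\Lambda$. We claim that for $0<\delta\le\ell/2$,
\begin{equation}\label{out9}
\mu\|G\|_{L^2(I)}\lesssim\delta\|\partial_\tau G\|_{L^2(I)}+\ell\|\partial_\tau Q_*\|_{L^2(I)}+\frac\ell\delta\|F_*\|_{L^2(I)} .
\end{equation}
Use the variable $t=\tau-\tau_0$, and let $I_\delta=\{\delta<|t|<\ell\}$. Let $Q_0$ be the value of $Q_*$ at $t=0$, and write $G=Q_0/m_\lambda+G_1$. On $I$ we have $|m_\lambda|\approx|\lambda t|$. By \eqref{out5} and Hardy's inequality,
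$$\mu\|G_1\|_{L^2(I_\delta)}\lesssim\ell\|\partial_\tau Q_*\|_{L^2(I)}+(\ell/\delta)\|F_*\|_{L^2(I)} .$$

To bound $Q_0$ we compare the two sides of the resonance. We have
$$|m_\lambda(t)^{-1}-m_\lambda(-t)^{-1}|\approx|\lambda t|^{-1},\qquad\|G(t)-G(-t)\|_{L^2(\delta,2\delta)}\lesssim\delta\|\partial_\tau G\|_{L^2(I)} .$$
Therefore
$$\|Q_0/m_\lambda\|_{L^2(I_\delta)}\lesssim|Q_0|\,|\lambda|^{-1}\delta^{-1/2}\lesssim\delta\|\partial_\tau G\|_{L^2(I)}+\|G_1\|_{L^2(I_\delta)} .$$
Finally $\|G\|_{L^2(I)}\lesssim\|G\|_{L^2(I_\delta)}+\delta\|\partial_\tau G\|_{L^2(I)}$ by Poincar\'e's inequality. This proves \eqref{out9}.

\emph{Step 4: Summation.} Choose $\delta=\min\{\ell/2,\e e^{\tau_0/8}\}$. Since $\tau_0\lesssim\Lambda$,
$$\tau_0^5\delta^2\lesssim\e^2e^{\tau_0/2},\qquad\tau_0^6(\ell/\delta)^2\lesssim\tau_0^6\big(1+\e^{-2}e^{-\tau_0/4}\big)\lesssim\e^{-2}.$$
The weights $\tau$ and $e^{\tau}$ vary by bounded factors on each $I$. Combining \eqref{out6}--\eqref{out9}, we obtain
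$$\|TP_\perp g\|^2_{L^2(\e^5<H<h_1)}\lesssim\int_{T(h_2)}^\infty\Big(\e^2e^{\tau/2}|\partial_\tau G|^2+\e^{-2}B_f^2+\la\lambda\ra^{-2}\tau^9B_q^2\Big)e^{-\tau/4}\,d\tau .$$
By \eqref{out1}--\eqref{out3}, the first two terms contribute $O(\cE^2)$. The last contributes at most a multiple of
$$\la\lambda\ra^{-2}\big(\|q\|_{L^\infty}^2+\|T^{9/2}\nabla q\|^2\big)\lesssim\la\lambda\ra^{-2}\|q\|_{W^{1,4}}^2 .$$
This proves \eqref{out0}.
\end{proof}

\section{Bounds near the vortex centers}\label{sec:in}

\subsection{The model problem}
We say that a function on $\R^2$ has mode $k$ if it has the form $v(r)e^{ik\vartheta}$ in polar coordinates.

\begin{lemma}\label{model}
Let $\e>0$, $c\in\R$ and $k\in\Z\setminus\{0\}$. Let $g\in H^1(\R^2)$ and $\varphi\in H^2(\R^2)$ have compact support and mode $k$. The following bounds hold with absolute constants.

(i) If $(r^2-c)g+8\varphi=f$ and $-\Delta\varphi=g+w$, then $\|g\|\lesssim\cE+\|w\|$.

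(ii) If $(r^2-c)g=f$, then $\|g\|\lesssim\cE$.
\end{lemma}

\begin{proof}
By scaling we may take $\e=1$, so that $\cE=\|\nabla g\|+\|f\|_{H^{-1}}$. By density we may take $g$ and $\varphi$ smooth.

\emph{Step 1: A commutator estimate for $|k|\ge2$.} In this step we allow tails $g=O(r^{-3})$, $\varphi=O(r^{-1})$, $f=O(r^{-3})$, with the corresponding decay of derivatives. Let $B=r^{-1}\partial_r$. Write $\varphi=r\phi(\log r)e^{ik\vartheta}$ and take the Fourier transform of $\phi$. Then $B$ and $-\Delta$ correspond to the symbols
$$1+i\xi\qquad\text{and}\qquad d(\xi)=k^2-(1+i\xi)^2 ,$$
and the $L^2(\R^2)$ norms of $B\varphi$ and $\Delta\varphi$ become $L^2(d\xi)$ norms. We have
$${\rm Re}\big[(1+i\xi)\overline{d}\,\big]=k^2-1-\xi^2,\qquad|d|^2\ge(3+\xi^2)^2+4\xi^2\ge\max\{16\xi^2,1+\xi^2\}.$$
Hence
\begin{equation}\label{in1}
\|B\varphi\|\le\|\Delta\varphi\|,\qquad8\,{\rm Re}\la B\varphi,-\Delta\varphi\ra\ge-\tfrac12\|\Delta\varphi\|^2 .
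\end{equation}

Fix a radial $j\in C_0^\infty(\R^2)$ with $j\ge0$ and $\int j=1$. Write $v^\flat=j*v$. Convolution with $j$ preserves the mode. For $z\in\R^2$,
$$(r^2-c)g^\flat+8\varphi^\flat=f^\flat+z\cdot V_1+V_0,$$
where
$$V_1=2\int j(z')z'\big(g(z-z')-g(z)\big)dz',\qquad V_0=-\int j(z')|z'|^2g(z-z')\,dz' .$$
Thus $\|V_1\|\lesssim\|\nabla g\|$, $\|V_0\|\lesssim\|g\|$ and $\|f^\flat\|\lesssim\|f\|_{H^{-1}}$. Moreover $\|rBg^\flat\|\le\|\nabla g\|$, and $\|Bg^\flat\|\le\|\Delta g^\flat\|\lesssim\|\nabla g\|$ by \eqref{in1}.

We pair the equation with $Bg^\flat$ and take real parts. Integration by parts in $r$ gives ${\rm Re}\la(r^2-c)g^\flat,Bg^\flat\ra=-\|g^\flat\|^2$ and $\la\varphi^\flat,Bg^\flat\ra=-\la B\varphi^\flat,g^\flat\ra$. We conclude that
\begin{equation}\label{in2}
\big|\,\|g^\flat\|^2+8\,{\rm Re}\la B\varphi^\flat,g^\flat\ra\big|\lesssim(\|g\|+\cE)\,\cE .
\end{equation}

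\emph{Step 2: Proof of (i) for $|k|\ge2$.} Since $g^\flat=-\Delta\varphi^\flat-w^\flat$, the bounds \eqref{in1} give
$$8\,{\rm Re}\la B\varphi^\flat,g^\flat\ra\ge-\tfrac12\|g^\flat+w^\flat\|^2-8\|g^\flat+w^\flat\|\,\|w\|\ge-\tfrac34\|g^\flat\|^2-C\|w\|^2 .$$
Now (i) follows from \eqref{in2} and $\|g-g^\flat\|\lesssim\|\nabla g\|$.

\emph{Step 3: Proof of (i) for $|k|=1$.} On radial profiles define
$$I_nv(r)=\int_0^1t^nv(tr)\,dt,\qquad\cW=1-4I_2 .$$
We regard $\cW$ as a map from mode $k$ to mode $3$. It preserves smoothness at the origin, since $\cW r=0$. It is an isometry in $L^2$, since it multiplies $r^{-1+i\xi}$ by $(i\xi-2)/(i\xi+2)$. Its adjoint is $v\mapsto v-4\int_0^1v(r/t)\,dt$. For modes $\pm1$ and $3$ we have $\|\nabla v\|\approx\|\partial_rv\|+\|v/r\|$, and this quantity is invariant under dilations. Hence $\cW$ and its adjoint are bounded in $\dot H^1$. It follows that $\cW$ is also bounded in $H^{-1}$.

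For $G=-\Delta\varphi$, with profile $-\varphi''-\varphi'/r+\varphi/r^2$, differentiation verifies the identities
$$r^3I_2G=r\varphi-r^2\varphi',\qquad r^5I_4G=-r^4\varphi'+3r^3\varphi-8r^3I_2\varphi .$$
They give $4r^2(I_2-I_4)G=-8\cW\varphi$. Also $\cW(r^2v)=r^2\cW v+4r^2(I_2-I_4)v$. Applying $\cW$ to the equation and using $g=G-w$, we find
$$(r^2-c)\cW g+8\widetilde\varphi=\cW f,\qquad\widetilde\varphi:=-\tfrac12r^2(I_2-I_4)w .$$
A direct computation shows that $-\Delta\widetilde\varphi=\cW w$ in mode $3$. The new functions have the tails allowed in Step 1. Thus \eqref{in2} and the first bound in \eqref{in1} yield
$$\|g\|^2=\|\cW g\|^2\lesssim\|w\|\|g\|+(\|g\|+\cE)\,\cE,$$
which proves (i).

\emph{Step 4: Proof of (ii).} Let $r_c=\max\{c,0\}^{1/2}$. Let $\chi(r)$ vanish for $|r-r_c|\le1$, equal $1$ for $|r-r_c|\ge2$, and be linear in between. Since $|r^2-c|\ge|r-r_c|(r+r_c)$, the function $\chi/(r^2-c)$ and its gradient are bounded. Pairing the equation with $\chi g/(r^2-c)$ gives $\int\chi|g|^2\lesssim\|f\|_{H^{-1}}\|g\|_{H^1}$. Comparing $g(r)$ with $g(r+4)$ gives $\|g\|^2\lesssim\int\chi|g|^2+\|\nabla g\|^2$. These two bounds imply (ii).
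\end{proof}

\subsection{Reduction to the model problem}

\begin{lemma}\label{coord}
Near the origin there is a smooth coordinate $z=re^{i\vartheta}=x-iy+O(x^2+y^2)$ in which $D=\Omega\,\partial_\vartheta$, with $\Omega=1-r^2/8$.
\end{lemma}

\begin{proof}
The function $\Omega=2\pi/T$ is smooth near the origin, and equals $1-(x^2+y^2)/8$ up to fourth order terms. The flow $\Psi_\vartheta$ of $u/\Omega$ is $2\pi$-periodic. Its linearization at the origin multiplies $x-iy$ by $e^{i\vartheta}$. The function
$$z_1=\frac1{2\pi}\int_0^{2\pi}e^{-i\vartheta}(x-iy)\circ\Psi_\vartheta\,d\vartheta=x-iy+O(x^2+y^2)$$
is therefore a smooth local coordinate with $z_1\circ\Psi_\vartheta=e^{i\vartheta}z_1$. In this coordinate $\Omega$ is smooth and radial. So $\Omega=1-|z_1|^2\beta_1/8$, where $\beta_1$ is smooth and radial and $\beta_1(0)=1$. We take $z=z_1\sqrt{\beta_1}$.
\end{proof}

\begin{proposition}\label{inner}
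For each $\eta>0$ there are $h_1\in(1,2)$ and $C_\eta$ with the following property. Let $\e\in(0,1]$, $\lambda\in\R$, $q\in H^2$, and let $g\in H^1$ be a mean zero solution of \eqref{tr}. If $(-\Delta-1)q=i\lambda g$, then
\begin{equation}\label{in0}
\|P_\perp g\|_{L^2(|H|>h_1)}\le\eta\,\mu\|g\|+C_\eta\big(\cE+\la\lambda\ra^{-1}\|q\|_{H^1}\big).
\end{equation}
If instead $q=0$, then $\|P_\perp g\|_{L^2(|H|>h_1)}\le C_\eta\cE$.
\end{proposition}

\begin{proof}
We use the coordinate of Lemma \ref{coord}, in which $P_0$ is the average in $\vartheta$. Let $\rho\in(0,1/2)$ be small. Let $\chi(r)$ be a smooth cutoff, with $0\le\chi\le1$, supported in $r\le\rho$ and equal to $1$ for $r\le\rho/2$. Let $h_1$ be the value of $H$ at $r=\rho/2$.

Denote by $g_k,q_k,f_k$ the components of mode $k$ of $\chi g,\chi q,\chi f$, and put $\cE_k=\e\|\nabla g_k\|+\e^{-2}\|f_k\|_-$, with norms taken in the $z$ plane. Different modes are orthogonal in these norms. Hence
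\begin{equation}\label{in3}
i(k\Omega-\lambda)g_k=q_k+f_k,\qquad\sum_k\cE_k^2\lesssim_\rho\cE^2 .
\end{equation}
We must bound $\sum_{k\ne0}\|g_k\|^2$.

\emph{Case I: $|1-\lambda/k|>\rho^2$.} Then $|k\Omega-\lambda|\gtrsim_\rho|k|+|\lambda|$ for $r\le\rho$. Pairing \eqref{in3} with $g_k/(k\Omega-\lambda)$ gives
$$\|g_k\|^2\lesssim_\rho\la\lambda\ra^{-1}\|q_k\|\|g_k\|+\|f_k\|_-\|g_k\|_+ .$$
Therefore $\|g_k\|\lesssim_\rho\la\lambda\ra^{-1}\|q_k\|+\cE_k$.

\emph{Case II: $|1-\lambda/k|\le\rho^2$.} Here $|k|\approx\la\lambda\ra$ and $\mu\approx1$. With $\varphi_k=q_k/(ik)$ and $c=8(1-\lambda/k)$, equation \eqref{in3} becomes
$$(r^2-c)g_k+8\varphi_k=8if_k/k .$$
If $q=0$, then Lemma \ref{model}(ii) gives $\|g_k\|\lesssim\cE_k$, which completes the proof of the last assertion.

Suppose that $(-\Delta-1)q=i\lambda g$. The Laplacian of the torus has the form $\Delta_z+O(r)\nabla_z^2+O(1)\nabla_z$, and $\|\nabla^2q\|\le|\lambda|\|g\|+\|q\|$. Hence
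$$-\Delta_z(\chi q)=i\lambda\chi g+W,\qquad\|W\|\le C\rho|\lambda|\|g\|+C_\rho\|q\|_{H^1},$$
with $C$ independent of $\rho$. So $-\Delta_z\varphi_k=g_k+w_k$, where $w_k=(\lambda/k-1)g_k+W_k/(ik)$. Summing over the modes of Case II,
$$\Big(\sum\|w_k\|^2\Big)^{1/2}\le C\rho\,\mu\|g\|+C_\rho\la\lambda\ra^{-1}\|q\|_{H^1}.$$
Lemma \ref{model}(i) gives $\|g_k\|\lesssim\cE_k+\|w_k\|$ with an absolute constant. We sum in $k$ and choose $\rho$ small in terms of $\eta$ to obtain \eqref{in0}.
\end{proof}

\section{The limiting absorption argument}\label{sec:lap}

\subsection{The boundary layer at zero frequency}
The equation $Dg=p$ has $L^2$ solutions for some nonzero $p\in E$, namely the last three functions in \eqref{six}. The next lemma shows that they cannot be approximated by functions with small $\cE$.

\begin{lemma}\label{layer}
There is $\e_0>0$ such that the following holds for $\e\le\e_0$. If $g,w\in H^1$, $p\in E$ and $Dg=p+w+f$, then
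\begin{equation}\label{lay0}
\|p\|\lesssim\cE+\e^{-1}\|w\|_+ .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: Two bounds in the layer $\Sigma=\{|H|\le2\e^2\}$.} We claim that
\begin{equation}\label{lay1}
\int_\Sigma|\nabla H|^2\lesssim\e^2,\qquad\int_\Sigma|w|\lesssim\e\|w\|_+ .
\end{equation}
The first bound follows from \eqref{kappa}. For the second, recall that $H=2\cos a\cos b$. After translating and possibly exchanging $a$ and $b$, we can cover $\Sigma$ by finitely many sets of the form
$$|a|\le2,\qquad|b|\le C\min\{\e,\e^2/|a|\}.$$
The width $\min\{\e,\e^2/|a|\}$ has $L^2(da)$ norm $O(\e^{3/2})$. The one dimensional Sobolev inequality gives $\|\sup_b|w|\,\|_{L^2(da)}\lesssim\e^{-1/2}\|w\|_+$. The Cauchy--Schwarz inequality now proves \eqref{lay1}.

\emph{Step 2: Test functions.} Let $\Theta\in C_0^\infty(-2,2)$ be constant near $0$. Let $\zeta$ be bounded and smooth in each open cell. Assume that in both cells $\nabla\zeta$ agrees with one smooth curl free field $V$ on $\T^2$, with $|V|\lesssim|\nabla H|$. Then $v=\Theta'(H/\e^2)\zeta$ is smooth, bounded and supported in $\Sigma$, and $\|v\|_+\lesssim1$ by \eqref{lay1}. Since $Dv=\e^2\nabla^\perp[\Theta(H/\e^2)]\cdot V$, two integrations by parts give
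$$\Big|\int(Dg)v\Big|=\e^2\Big|\int\Theta(H/\e^2)\,\nabla^\perp g\cdot V\Big|\lesssim\e^3\|\nabla g\| .$$
Using the equation and \eqref{lay1}, we conclude that
\begin{equation}\label{lay2}
\e^{-2}\Big|\int pv\Big|=\Big|\int_\R\Theta'(t)\oint_{H=\e^2t}p\,\zeta\,ds\,dt\Big|\lesssim\cE+\e^{-1}\|w\|_+ .
\end{equation}

\emph{Step 3: The coefficients of $p$.} Write $p=p_1\sin x+p_2\sin y+p_3(\cos x-\cos y)+p_4H$. Pairing the equation with $H$ gives $|p_4|\lesssim\|w\|+\|f\|_-$.

Next take $\zeta=y_c/2-\sin(2y_c)/4$, so that $V=(0,\sin^2y)$, and take $\Theta=1$ near $0$. Since $\zeta\circ R^2=-\zeta$, the terms with $p_3$ and $p_4$ drop out of $\oint p\zeta\,ds$. So does the term with $p_1$, because $\sin x\,ds=-dy$. Since $\sin y\,ds=dx$, Green's formula gives
$$\oint_{H=h}p\,\zeta\,ds=p_2\,{\rm sgn}(h)\int_{\{H/h>1\}}\sin^2y\,dx\,dy .$$
The integral in \eqref{lay2} thus equals $p_2\big(-\int_{\T^2}\sin^2y+o(1)\big)$ as $\e\to0$. This bounds $p_2$. Exchanging the roles of $x$ and $y$ bounds $p_1$.

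Finally take $\zeta=\cos x-\cos y$, and a nonzero $\Theta\ge0$ supported in $(1,2)$. By the symmetry $R$, only $p_3$ contributes. We have $\zeta^2=4-H^2-2|\nabla H|^2$. By \eqref{period} and \eqref{kappa},
$$\oint_{H=h}\zeta^2\,ds=-16\log h+{\rm const}+o(1)\qquad\text{as }h\to0^+ .$$
The integral in \eqref{lay2} therefore equals $p_3\big(16\int\Theta(t)\,dt/t+o(1)\big)$. This bounds $p_3$.
\end{proof}

\subsection{Proof of Proposition \ref{LAP}}
Let $f=\Pi Dg-i\lambda Mg$, and set
\begin{equation}\label{lap1}
p=(1-\Pi)Dg\in E,\qquad q=i\lambda Kg+p .
\end{equation}
Then \eqref{tr} holds, and $(-\Delta-1)q=i\lambda g$. For $v\in E$ we have
\begin{equation}\label{lap2}
\la p,v\ra=-\la g,Dv\ra=-\la P_\perp g,Dv\ra .
\end{equation}

\emph{Step 1: The streamline average.} By \eqref{J1}, $\|\Pi DJg-i\lambda MJg\|+\|g-Jg\|\lesssim\e\cE$. If $v\in X$ and $Dv\in E$ in the sense of distributions, then $\la\Pi DJg,v\ra=-\la Jg,Dv\ra=0$. For such $v$,
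\begin{equation}\label{lap3}
|\lambda|\,\big|[Jg,v]\big|\lesssim\e\cE\|v\| .
\end{equation}
The choice $v=P_0Jg$ gives $|\lambda|\|P_0Jg\|\lesssim|\lambda|\|P_\perp Jg\|+\e\cE$. Hence
\begin{equation}\label{lap4}
\mu\|g\|\lesssim\mu\|P_\perp g\|+\e\cE .
\end{equation}

\emph{Step 2: The estimate with a compact error.} We add the bounds of Propositions \ref{outer} and \ref{inner}, noting that $T$ is bounded on $\{|H|>1\}$. By \eqref{lap4}, we can fix $\eta$ so small that the term $\eta\mu\|g\|$ is absorbed. This gives
\begin{equation}\label{lap5}
\|TP_\perp g\|\lesssim\cE+\|K(\mu g)\|_{W^{1,4}}+\|p\| .
\end{equation}

\emph{Step 3: Removing the error.} Suppose that \eqref{LAP0} fails. Then there are sequences $\e_n,\lambda_n,g_n$ with $\|TP_\perp g_n\|=1$ and $0<\cE_n\to0$. Since $\|TP_\perp g_n\|\lesssim\|\nabla g_n\|\le\cE_n/\e_n$, we have $\e_n\to0$. Also $f_n\to0$ in $H^{-1}$. The operator $K:X\to W^{1,4}$ is compact. To contradict \eqref{lap5}, it therefore suffices to show that along a subsequence
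\begin{equation}\label{lap6}
\mu_ng_n\to0\ \text{weakly in }L^2,\qquad p_n\to0 .
\end{equation}
By \eqref{lap2}, both statements hold if $g_n\to0$ weakly. After passing to a subsequence, we are in one of three cases.

\emph{Case I: $\lambda_n\to\lambda\in[-\infty,\infty]\setminus\{0\}$.} By \eqref{lap4}, $g_n$ is bounded in $L^2$. Let $g_\infty\in X$ be a weak limit. If $\lambda$ is infinite, we divide the equation by $\lambda_n$ and find $Mg_\infty=0$. If $\lambda$ is finite, then $\Pi Dg_\infty=i\lambda Mg_\infty$, and Lemma \ref{spec} applies. In both cases $g_\infty=0$.

\emph{Case II: $\lambda_n\to0$ and $|\lambda_n|\ge\e_n\cE_n^{1/2}$.} Again $g_n$ is bounded by \eqref{lap4}. A weak limit $g_\infty\in X$ satisfies $Dg_\infty\in E$, so we may take $v=g_\infty$ in \eqref{lap3}. This gives $[g_n,g_\infty]=O(\cE_n^{1/2})$, and hence $g_\infty=0$.

\emph{Case III: $|\lambda_n|\le\e_n\cE_n^{1/2}$.} By \eqref{lap4}, $|\lambda_n|\|g_n\|\lesssim\e_n\cE_n^{1/2}$. In particular $\mu_ng_n\to0$. The functions $w_n=i\lambda_nMg_n$ satisfy
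$$\|w_n\|_+\lesssim|\lambda_n|\big(\|g_n\|+\cE_n\big)=o(\e_n).$$
Since $Dg_n=p_n+w_n+f_n$, Lemma \ref{layer} gives $p_n\to0$.

Thus \eqref{lap6} holds in every case, and Proposition \ref{LAP} is proved. \qed

\section{Bounds for the averaged equation}\label{sec:avg}

The function $\Xi z:=-\Delta z-M\cA z$ measures how far a solution of the averaged equation is from solving the full one. The weight $T$ in \eqref{LAP0} is needed to control it.

\begin{lemma}\label{defect}
For $z$ in the domain of $\cA$ and $v\in H^1$,
\begin{equation}\label{def0}
|\la v,\Xi z\ra|\lesssim\|TP_\perp v\|\,\|\cA z\| .
\end{equation}
\end{lemma}

\begin{proof}
Write $z=Z(H)$ and $P_0M\cA z=W(H)$. Every level set $\{H=h\}$ with $|h|<2$ contains regular points, so $Z\in H^1_{\rm loc}(-2,2)$. The identity $\la\nabla z,\nabla v\ra=\la M\cA z,v\ra$ holds for $v\in N\cap H^1$. It also holds for $v=1$ and $v=H$, where both sides vanish. Hence
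$$\int_{-2}^2\kappa Z'\Theta'\,dh=\int_{-2}^2TW\Theta\,dh\qquad\text{for all }\Theta\in C^\infty([-2,2]).$$
It follows that $\kappa Z'(h)=\int_h^2TW=-\int_{-2}^hTW$. We use \eqref{kappa}, with Hardy's inequality for $|h|>1$ and the Cauchy--Schwarz inequality for $|h|\le1$, to get
$$\|Z'(H)\|\lesssim\|W(H)\|\lesssim\|\cA z\| .$$

The function $Z'$ is locally absolutely continuous on $(-2,2)$, and $\kappa Z''=T(hZ'-W)$. Therefore
$$\Delta z=\frac{T|\nabla H|^2}{\kappa(H)}\,(HZ'-W)-HZ'$$
as distributions away from the four critical points of $H$. Points have zero $H^1$ capacity, so the identity holds on $\T^2$. Since $|\nabla H|^2\le2(2-|H|)\lesssim\kappa(H)$, we obtain $\|T^{-1}\Xi z\|\lesssim\|\cA z\|$. Averaging the identity over a streamline gives $P_0\Delta z=-W$. Thus $\Xi z$ has zero streamline average, and \eqref{def0} follows.
\end{proof}

We split $X$ into a slow and a fast part by the $[\cdot,\cdot]$-orthogonal projections
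\begin{equation}
\cP_\e={\bf 1}_{[0,\e^{-2}]}(\cA)\,\cP,\qquad\cQ_\e=1-\cP_\e .
\end{equation}

\begin{lemma}\label{fast}
Let $\e\in(0,1]$ and $v\in X\cap H^1$.

(i) We have $\|\cQ_\e v\|\lesssim\|TP_\perp v\|+\e\|\nabla v\|$.

(ii) If $Dv=w_0+\Delta w_1$ with $w_0\in L^2$ and $w_1\in H^1$, then
$$\|TP_\perp v\|\lesssim\Lambda^2\big(\|w_0\|+\e^{-2}\|\nabla w_1\|+\e^2\|\nabla v\|\big).$$
\end{lemma}

\begin{proof}
(i) Since $P_0v\in N$, we have $\|v-\cP v\|_M\le\|P_\perp v\|_M$. It remains to bound $v_1=(\cP-\cP_\e)v$. Let $z=\cA^{-1}v_1$. Then $\|\nabla z\|^2=[v_1,\cA^{-1}v_1]\le\e^2\|v_1\|_M^2$. By Lemma \ref{defect},
$$\|v_1\|_M^2=[v,\cA z]=\la\nabla v,\nabla z\ra-\la v,\Xi z\ra\lesssim\big(\e\|\nabla v\|+\|TP_\perp v\|\big)\|v_1\|_M .$$

(ii) The region $|H|\le\e^9$ is covered by \eqref{J2}. On its complement $T\lesssim\Lambda$. There, Wirtinger's inequality on each orbit bounds the norm of $TP_\perp v$ by a multiple of $\Lambda\|v-Jv\|+\Lambda^2\|DJv\|$. We conclude with \eqref{J1} and $\|J\Delta w_1\|\lesssim\e^{-2}\|\nabla w_1\|$.
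\end{proof}

\section{Decay of propagators using resolvent bounds}\label{sec:time}

From now on $\e=\nu^{1/4}\le1$. We consider the equations
\begin{equation}\label{ev}
M\partial_tg\pm\Pi Dg=\nu\beta(t)\Delta g,\qquad g(t)\in X,
\end{equation}
where $\beta:\R\to[1,3]$ is Lipschitz and monotone. All constants below are independent of $\beta$ and of the sign. Let $U(t,s)$, $t\ge s$, be the propagator of this parabolic equation, and let
$$\overline U(t,s)=\exp\Big(-\nu\cA\int_s^t\beta\Big)\cP .$$
The energy identity is
\begin{equation}\label{en}
\|g(t)\|_M^2+2\nu\int_s^t\beta\|\nabla g\|^2\,dt'=\|g(s)\|_M^2 .
\end{equation}
Operator norms and adjoints refer to $[\cdot,\cdot]$. Thus $U$ is a contraction. The adjoint of $U(t,s)$ is the propagator of \eqref{ev} with the opposite sign and with $\beta$ replaced by $\beta(s+t-\cdot)$. This replacement does not change the self-adjoint operator $\overline U(t,s)$.

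\begin{lemma}\label{L2t}
Every solution of \eqref{ev} on $[s,\infty)$ satisfies
\begin{equation}\label{L2t0}
\int_s^\infty\|P_\perp g\|^2\,dt+\int_s^\infty\|\cQ_\e g\|^2\,dt\lesssim\e^{-2}\|g(s)\|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\chi(t)=\min\{\e^2(t-s),1\}$ for $t\ge s$, and $\chi(t)=0$ for $t<s$. By \eqref{en}, $\chi g\in L^2(\R;H^1)$. We have
$$M\partial_t(\chi g)\pm\Pi D(\chi g)=f:=\chi'Mg+\nu\beta\chi\Delta g,\qquad\|f\|_-\lesssim|\chi'|\|g\|+\e^3\|\nabla g\| .$$
We take the Fourier transform in $t$, apply Proposition \ref{LAP} at almost every frequency, and use Plancherel's theorem. Together with \eqref{en}, this gives
$$\int\chi^2\|TP_\perp g\|^2dt\lesssim\e^2\int_s^\infty\|\nabla g\|^2dt+\e^{-4}\int|\chi'|^2\|g\|^2dt\lesssim\e^{-2}\|g(s)\|^2 .$$
By Lemma \ref{fast}(i) and \eqref{en}, this bounds both integrals in \eqref{L2t0} over $t\ge s+\e^{-2}$. On the remaining interval we use \eqref{en} alone.
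\end{proof}

\begin{lemma}\label{slow}
For all $t\ge s$,
\begin{equation}\label{slow0}
\big\|\cP_\e\big(U(t,s)-\overline U(t,s)\big)\big\|+\big\|\big(U(t,s)-\overline U(t,s)\big)\cP_\e\big\|\lesssim\e\Lambda^2 .
\end{equation}
\end{lemma}

\begin{proof}
By taking adjoints, it suffices to bound the first term. Let $g$ solve \eqref{ev} with $\|g(s)\|\le1$, and let $z_1$ be a unit vector in the range of $\cP_\e$. For $s\le t'\le t$ put $z(t')=\overline U(t,t')z_1$ and $d=t-t'$. Then $\partial_{t'}z=\nu\beta\cA z$. By the spectral theorem,
\begin{equation}\label{slow1}
\nu^j\|\cA^jz(t')\|\lesssim\min\{\e^2,d^{-1}\}^j,\qquad j=1,2 .
\end{equation}
Since $Dz=0$, we have $\partial_{t'}[g,z]=-\nu\beta\la g,\Xi z\ra$. Hence
\begin{equation}\label{slow2}
\big[\big(U(t,s)-\overline U(t,s)\big)g(s),z_1\big]=-\nu\int_s^t\la g,\Xi(\beta z)\ra\,dt' .
\end{equation}
The function $z$ is $R$-invariant. We may therefore replace $g$ by its average over the four rotations. Then $\Pi Dg=Dg$ by \eqref{inv}.

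The gain in \eqref{slow2} comes from oscillation in time. The primitive $\Gamma(t')=\int_{t'}^tg$ satisfies
$$\pm D\Gamma(t')=Mg(t')-Mg(t)+\Delta\int_{t'}^t\nu\beta g .$$
By \eqref{en}, $\int_{t'}^t\|\nabla g\|\lesssim\e^{-2}d^{1/2}$. Lemma \ref{fast}(ii) thus gives
\begin{equation}\label{slow3}
\|TP_\perp\Gamma(t')\|\lesssim\Lambda^2(1+d^{1/2}).
\end{equation}
Integrating by parts,
$$\nu\int_s^t\la g,\Xi(\beta z)\ra\,dt'=\nu\beta(s)\la\Gamma(s),\Xi z(s)\ra+\int_s^t\big\la\Gamma,\Xi(\nu\beta'z+\nu^2\beta^2\cA z)\big\ra\,dt' .$$
We apply Lemma \ref{defect} with \eqref{slow1} and \eqref{slow3}, and use $\int|\beta'|\le2$. The right hand side is at most a multiple of
$$\Lambda^2\sup_{d>0}\,(1+d^{1/2})\min\{\e^2,d^{-1}\}+\Lambda^2\int_0^\infty(1+\sigma^{1/2})\min\{\e^4,\sigma^{-2}\}\,d\sigma\lesssim\e\Lambda^2 .$$
This proves \eqref{slow0}.
\end{proof}

\begin{proposition}\label{prop}
There is $c>0$ such that for all sufficiently small $\nu$ and all $t\ge0$,
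\begin{equation}\label{prop0}
\|U(t,0)-\overline U(t,0)\|\lesssim e^{-c\e^2t}+\e\Lambda^2 .
\end{equation}
\end{proposition}

\begin{proof}
Since $\cP_\e\overline U\cQ_\e=0$, Lemma \ref{slow} gives
\begin{equation}\label{prop1}
\|\cP_\e U(t,s)\cQ_\e\|\lesssim\e\Lambda^2\qquad\text{for }t\ge s .
\end{equation}
Let $t_1=A\e^{-2}$, and let $g$ be a solution with $g(s)=\cQ_\e g(s)$ and $\|g(s)\|_M=1$. By \eqref{en}, \eqref{L2t0} and \eqref{prop1},
$$\|g(s+t_1)\|_M^2\le\frac1{t_1}\int_s^{s+t_1}\big(\|\cQ_\e g\|_M^2+\|\cP_\e g\|_M^2\big)\,dt\lesssim A^{-1}+\e^2\Lambda^4 .$$
Fixing $A$ large, we obtain $\|U(s+t_1,s)\cQ_\e\|\le1/2$ for all $s$ and all small $\nu$.

Let $b_n=\|U(nt_1,0)\cQ_\e\|$. Inserting $1=\cQ_\e+\cP_\e$ at time $nt_1$ and using \eqref{prop1}, we find $b_{n+1}\le b_n/2+C\e\Lambda^2$. Hence $b_n\le2^{-n}+2C\e\Lambda^2$. Since $U$ is a contraction, $\|U(t,0)\cQ_\e\|\le b_n$ for $t\ge nt_1$.

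Finally, we write
$$U-\overline U=(U-\overline U)\cP_\e+U\cQ_\e-\overline U\cQ_\e .$$
The first term is bounded by Lemma \ref{slow}, and the second was just estimated. The third satisfies $\|\overline U(t,0)\cQ_\e\|\le e^{-\e^2t}$ by the definition of $\cQ_\e$.
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

\subsection{Proof of Theorem \ref{main}}
Introduce the time $t_*=(1-e^{-\nu t})/\nu$. For $t\le\nu^{-1}$, equation \eqref{eqg} becomes \eqref{ev} with the plus sign and $\beta=e^{\nu t}=(1-\nu t_*)^{-1}\in[1,e]$. We extend $\beta$ to $\R$ by constants. We have $dt=\beta\,dt_*$ and $t/e\le t_*\le t$, and
$$g(t)=U(t_*,0)g_0,\qquad\overline g(t)=\overline U(t_*,0)g_0 .$$
Parts (i) and (ii) now follow from Lemma \ref{L2t} and Proposition \ref{prop}.

The symmetry condition in (iii) is preserved by $U$. It implies $P_0g=0$ and $\cP g=0$. For such solutions of \eqref{ev}, the bounds \eqref{en} and \eqref{L2t0} give
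$$\|g(s+A\e^{-2})\|_M^2\lesssim A^{-1}\|g(s)\|_M^2 .$$
We fix $A$ large and iterate. By \eqref{defg}, this proves (iii).

For (iv), fix a nonzero radial function $\phi\in C_0^\infty(\R^2)$ supported in the unit disc. On $\T^2$ define
$$w=(x-iy)\,\phi(x/\e,y/\e),\qquad v=(-\Delta-1)w .$$
Then $v$ is odd and orthogonal to $E$, so $v\in X$ and $Kv=\Pi w$. For small $\e$ we have $\|w\|\lesssim\e^2\|v\|$ and $\|\nabla^jv\|\lesssim\e^{-j}\|v\|$, $j=1,2$. On the support of $v$, $u=(y,-x)+O(\e^3)$. Also $(y\partial_x-x\partial_y)v=iv$. Therefore
$$\|\Pi Dv-iMv\|+\nu\|\Delta v\|\lesssim\e^2\|v\| .$$
Duhamel's formula gives $\|U(t_*,0)v-e^{-it_*}v\|\lesssim\e^2t_*\|v\|$. Since $\int v^2=0$, the norm of ${\rm Re}(e^{-it_*}v)$ equals $\|v\|/\sqrt2$ for all $t_*$. Part (iv) thus holds for the real odd datum $\omega_0=M\,{\rm Re}\,v$, after decreasing $c_0$ if necessary. \qed

\subsection{Proof of Theorem \ref{passive}}
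Propositions \ref{outer} and \ref{inner} with $q=0$ give directly, for mean zero $g\in H^1$,
\begin{equation}\label{pas}
\|TP_\perp g\|\lesssim\e\|\nabla g\|+\e^{-2}\|(D-i\lambda)g\|_- .
\end{equation}
Now let $X$ be the space of all mean zero functions, and take $M=1$ and $\beta=1$. The arguments of sections \ref{sec:avg} and \ref{sec:time} apply without change, with \eqref{pas} in place of Proposition \ref{LAP}. Lemma \ref{L2t} and Proposition \ref{prop} then give the two bounds on $\T^2$.

Propositions \ref{outer} and \ref{inner} were proved one cell at a time, so \eqref{pas} holds on each finite cover of $\T^2$. The bound for $P_\perp g$ in Lemma \ref{L2t} uses only \eqref{pas} and the energy identity, so it holds there as well. Finally, since $H=2\cos a\cos b$, the four cell flow is obtained from a double cover of $\T^2$ by a similarity and a rescaling of time. \qed

\end{document}
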